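\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Superquadratic Newtonian Systems in Which Every Solution Is Unbounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

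\begin{abstract}
\noindent For every $d\ge2$ we construct a smooth, strictly convex, time-periodic potential $V$ on $\R^d$ which satisfies the Ambrosetti--Rabinowitz condition and for which every solution of $\ddot q+\nabla V(t,q)=0$ grows exponentially in amplitude. In particular, the system has no periodic solution of any period, and its Dirichlet and Neumann problems over one period have no solution. The classical multiplicity theorems for scalar superlinear equations therefore fail for gradient systems. We also show that the symmetry-breaking force in the example has the least possible order of growth: any force of smaller order leaves infinitely many periodic solutions.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $V:\R/\Z\times\R^d\to\R$ be a time-periodic potential, and consider Newton's equation
\begin{equation}\label{newton}
\ddot q+\nabla V(t,q)=0 ,
\end{equation}
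where $\nabla$ is the gradient in $q$. The potential is \emph{superquadratic}, in the sense of Ambrosetti--Rabinowitz \cite{AR}, if there are $\theta>2$ and $r_0>0$ such that
\begin{equation}\label{AR}
0<\theta V(t,q)\le q\cdot\nabla V(t,q)\qquad\text{for }|q|\ge r_0 .
\end{equation}
Under this condition large solutions oscillate rapidly, and one expects many of them to close up. For a single equation the expectation is correct.

\begin{theorem}[Jacobowitz \cite{Jac}, Hartman \cite{Har}]\label{JH}
Let $d=1$, and let $V$ be smooth and satisfy \eqref{AR} and $\partial_qV(t,0)=0$. Then \eqref{newton} has an unbounded sequence of $1$-periodic solutions.
\end{theorem}

\noindent The corresponding results for the Dirichlet problem go back to Nehari \cite{Neh}, Hartman \cite{Har} and Struwe \cite{StrODE}. We refer to \cite{DZ,Gid,FFS,CG} for results in one degree of freedom that do not assume an equilibrium. These theorems count zeros or rotations in the phase plane, and they need no symmetry of $V$.

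For $d\ge2$ the main tool is the action functional. If $V$ is even in $q$, equivariant minimax theory gives infinitely many periodic solutions \cite{AR,RabBook}. If $V\ge0$ and $V=o(|q|^2)$ at the origin, there is at least one nonzero periodic solution \cite{Rab78,RabBook}. When symmetry is broken by a forcing term, one has the following.

\begin{theorem}[Bahri--Berestycki \cite{BB2}, Long \cite{Long}]\label{BBL}
Let $V(t,q)=V_0(q)-f(t)\cdot q$, where $V_0\in C^1(\R^d)$ satisfies \eqref{AR} and $f\in L^2(\R/\Z;\R^d)$. Then \eqref{newton} has infinitely many $1$-periodic solutions.
\end{theorem}

\noindent There are extensions to other time-dependent terms of lower order and to first order Hamiltonian systems \cite{BB2,BB3,Long,Rab83}. Higher dimensional twist theorems cover weakly coupled systems \cite{BO,FS}. In each of these results, the system is close to one that is symmetric, autonomous or decoupled. This line of work leaves open whether such closeness is needed.

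\begin{question}\label{Q}
Let $d\ge2$ and let $V$ be smooth and satisfy \eqref{AR}. Does \eqref{newton} have infinitely many $1$-periodic solutions? Does it have at least one periodic solution? Does the Dirichlet problem $q(0)=q(1)=0$ have a solution?
\end{question}

\noindent This is the version for ordinary differential systems of the problem, associated with Rabinowitz and Struwe, of removing the symmetry hypothesis from the multiplicity theorem of \cite{AR}. See \cite{LiLi} for the history of that problem and for a recently announced positive answer for scalar elliptic equations.

A related problem, raised by Littlewood, asks whether the solutions of \eqref{newton} are bounded. For $d=1$ some solutions may escape \cite{Lit}, although none do for polynomial potentials with smooth coefficients and constant leading coefficient \cite{DiZe}. In several degrees of freedom, mechanisms of exponential energy growth are known for billiards with moving walls \cite{GRT}. In this paper we show that \emph{all} solutions of \eqref{newton} can escape, so that every part of Question \ref{Q} has a negative answer.

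\subsection{Main Results}

Write $\jb q=(1+|q|^2)^{1/2}$. The angular momentum of a planar curve $q(t)$ is
\[
L(t)=q\wedge\dot q=q_1\dot q_2-q_2\dot q_1 .
\]

\begin{theorem}\label{main}
There is $\mu_0>2$ such that for every $\mu\in(2,\mu_0)$ there are $V\in C^\infty(\R/\Z\times\R^2)$ and constants $A,c,C>0$ with the following properties.
\begin{enumerate}
\item $c\jb q^\mu\le V\le C\jb q^\mu$ and $c\jb q^{\mu-2}\Id\le\nabla^2V\le C\jb q^{\mu-2}\Id$. Moreover, for every $\theta\in(2,\mu)$, condition \eqref{AR} holds with some $r_0$.
\item For $t\in[0,1]$ we have $V(t,q)=A\jb q^\mu$ whenever $|t-\frac12|\ge\frac14\jb q^{1-\mu/2}$.
\item Every solution of \eqref{newton} is defined on $\R$ and satisfies
\begin{equation}\label{gain}
L(k+1)\ge L(k)+c\,\bigl(1+|L(k)|\bigr)\qquad\text{for all }k\in\Z .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge2$ and $\mu\in(2,\mu_0)$. There is $V\in C^\infty(\R/\Z\times\R^d)$, strictly convex in $q$, comparable to $\jb q^\mu$ and satisfying \eqref{AR}, such that:
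\begin{enumerate}
\item for every solution of \eqref{newton}, $\max_{[k,k+1]}|q|$ grows at least exponentially as $k\to+\infty$ and as $k\to-\infty$. In particular, there is no periodic solution of any period;
\item no solution satisfies a homogeneous Dirichlet or Neumann condition at each endpoint of $[0,1]$.
\end{enumerate}
\end{corollary}

\noindent To our knowledge these are the first examples of \eqref{newton} which satisfy \eqref{AR} and do not have infinitely many periodic solutions. Theorem \ref{JH} assumes an equilibrium, but adding that assumption does not restore its conclusion.

\begin{theorem}\label{equilibrium}
There is $V\in C^\infty(\R/\Z\times\R^2)$, nonnegative, zero for $|q|\le1$ and satisfying \eqref{AR}, for which the solutions of \eqref{newton} that are bounded on $\R$ form a bounded set in $C^1(\R)$. The solutions with $q(0)=q(1)=0$ form a bounded set in $C^1([0,1])$.
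\end{theorem}

Our last result determines how much symmetry breaking such an example needs. For $P:\R/\Z\times\R^d\to\R$, define the \emph{impulse} of $P$ at radius $R$ by
\[
\pi_P(R)=\int_0^1\max_{|q|\le R}|\nabla P(t,q)|\,dt .
\]

\begin{theorem}\label{threshold}
\begin{enumerate}
\item Let $d\ge1$ and $\mu>2$. Let $V_0\in C^2(\R^d)$ be even, comparable to $\jb q^\mu$, and satisfy \eqref{AR}. If $P\in C^2(\R/\Z\times\R^d)$ and
\[
\pi_P(R)=o(R^{\mu/2})\qquad\text{as }R\to\infty,
\]
then \eqref{newton} with $V=V_0+P$ has an unbounded sequence of $1$-periodic solutions.
\item The potentials of Corollary \ref{cor} have the form $V_0+P$, with $V_0$ as above and $\pi_P(R)=O(R^{\mu/2})$.
\end{enumerate}
\end{theorem}

\noindent Part 1 is proved by the classical method of perturbation from symmetry. Part 2 shows that, for $d\ge2$ and $\mu\in(2,\mu_0)$, the order of growth at which this method stops working is the order at which periodic solutions can disappear.

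\begin{remark}
Our examples have $\mu$ close to $2$, and $\partial_tV$ is as large as $\jb q^{\mu/2-1}V$. We do not know the answer to Question \ref{Q} if one also requires $\theta$ to be large, or requires $|\partial_tV|\le C(1+|V|)$.
\end{remark}

\subsection{Main Ideas}

A large solution oscillates many times in one period, so its phase cannot be controlled. We therefore follow only its angular momentum, which is constant whenever the potential is radial.

\begin{itemize}
\item We start with a map of the phase space $\R^4$ that increases the angular momentum of every point. It is built from the M\"obius flow on $S^3$, lifted to a homogeneous Hamiltonian flow. Eliashberg--Kim--Polterovich \cite{EKP} used these M\"obius maps to construct a positive contractible loop of contactomorphisms, and Cant \cite{Cant} used them to construct contactomorphisms without translated points. Lemma \ref{mobius} is an elementary quantitative form of the same phenomenon.

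\item We approximate this map, uniformly up to infinity, by the time map of a Newtonian system whose force has linear growth. Approximation of Hamiltonian maps by shears and by mechanical systems is known on compact sets \cite{BT,KPS}. We need it on all of $\R^4$, and obtain it by writing the Hamiltonian as an average of functions of one linear coordinate.

\item A Liouville transformation turns the resulting potential into a convex potential $W(s,y)$ with $s\,\partial_sW\ge0$.

\item We set $V(t,q)=\jb q^{2\gamma}W(\jb q^\gamma t,q)$ with $\gamma>0$ small. A solution of size $\rho$ then follows the model $W$ at speed $\rho^\gamma$, with an error that is small uniformly in $\rho$. The inequality $s\,\partial_sW\ge0$ yields \eqref{AR}.
\end{itemize}

For Theorem \ref{threshold} we compare the asymmetry of the action with the gaps between consecutive minimax values of the even problem. This argument is due to Bahri--Berestycki \cite{BB1}, Struwe \cite{Str} and Rabinowitz \cite{Rab82}, and we use it in the form given by Bolle \cite{Bolle}. The same comparison is used for hypersurfaces of constant or prescribed mean curvature in \cite{Dey,GMK}.

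\subsection{Paper Organization}
\begin{enumerate}
\item In \S\ref{background} we fix notation, study the M\"obius flow, and recall two standard facts from minimax theory.
\item In \S\ref{proofmain} we prove Theorem \ref{main}.
\item In \S\ref{consequences} we prove Corollary \ref{cor} and Theorem \ref{equilibrium}.
\item In \S\ref{sharp} we prove Theorem \ref{threshold}, using a deformation lemma proved in the appendix.
\end{enumerate}

\section{Background}\label{background}

\subsection{Phase space}

The letters $c,C$ denote positive constants that may change from line to line. We identify a position $x\in\R^2$ and a momentum $p\in\R^2$ with $z=x+ip\in\C^2$, and write $z\cdot z'$ for the real inner product on $\C^2=\R^4$. The Hamiltonian vector field of a function $H$ is $-i\nabla H$. Angular momentum is the function $L(z)=x\wedge p=\im(\bar z_1z_2)$.

We use the unitary basis $e=(1,i)/\sqrt2$, $e'=(1,-i)/\sqrt2$. If $z=\zeta e+\xi e'$, then
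\begin{equation}\label{Lformula}
L(z)=\tfrac12\bigl(|\zeta|^2-|\xi|^2\bigr).
\end{equation}
The reflection $M(z_1,z_2)=(z_1,-z_2)$ is unitary, hence symplectic, and $L\circ M=-L$.

\subsection{The M\"obius flow}

Consider the Hamiltonian
\begin{equation}\label{Hdef}
H(z)=|z|\,(z\cdot ie)=|z|\im\zeta,
\qquad\text{with vector field}\qquad
X(z)=|z|e-i\,\frac{\im\zeta}{|z|}\,z .
\end{equation}
The field $X$ is positively homogeneous of degree one and smooth away from $0$. It is therefore globally Lipschitz, with $X(0)=0$. Its flow $\varphi_t$ consists of Lipschitz maps that are positively homogeneous of degree one. Put $t_*=\log10$ and
\[
F(z)=\varphi_{t_*}(Mz)+e .
\]

\begin{lemma}\label{mobius}
For all $z\in\C^2$ we have $L(F(z))-L(z)\ge\frac15\jb z^2$.
\end{lemma}

\begin{proof}
Along a nonzero trajectory put $r=|z|$. By \eqref{Hdef}, $|\xi|$ is constant, and
\[
\dot r=\re\zeta,\qquad \re\dot\zeta=r+\frac{(\im\zeta)^2}{r}.
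\]
Define
\[
u=r\re\zeta,\qquad v=\tfrac12(r^2+|\zeta|^2)=r^2-\tfrac12|\xi|^2 .
\]
Then $\dot u=2v$ and $\dot v=2u$. By \eqref{Lformula}, $L=\frac12v-\frac34|\xi|^2$.

Take an initial point with $|z|=1$ and let $\delta=1-|\zeta|$. Initially we have
\[
|\xi|^2\le2\delta,\qquad \tfrac12\delta^2\le v\pm u\le2,\qquad L(z)=\tfrac12-|\xi|^2 .
\]
Denote values at time $t_*$ by a star. Since $v_*\pm u_*=100^{\pm1}(v\pm u)$, we get $v_*\ge25\delta^2$ and $u_*\ge-\frac1{100}$. The first inequality gives
\[
L(\varphi_{t_*}z)+L(z)\ge\tfrac{25}2\delta^2+\tfrac12-\tfrac74|\xi|^2
\ge\tfrac{25}2\delta^2-\tfrac72\delta+\tfrac12\ge\tfrac14 .
\]
If $\re\zeta_*<0$, then $(\re\zeta_*)^2\le r_*|\re\zeta_*|=-u_*$. Hence $\re\zeta_*\ge-\frac1{10}$ in all cases.

Now let $z$ be arbitrary, and apply these two estimates to $Mz$, using homogeneity. By \eqref{Lformula}, translating a point by $e$ adds $\re\zeta+\frac12$ to $L$. Therefore
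\[
L(F(z))-L(z)=L(\varphi_{t_*}Mz+e)+L(Mz)\ge\tfrac14|z|^2-\tfrac1{10}|z|+\tfrac12\ge\tfrac15\jb z^2. \qedhere
\]
\end{proof}

\subsection{Two facts from minimax theory}\label{facts}

The following are used only in \S\ref{sharp}; see \cite{RabBook}.
\begin{itemize}
\item \emph{The Borsuk--Ulam theorem.} If $O\subset\R^k$ is a bounded symmetric open neighborhood of $0$ and $n<k$, then every odd continuous map $\partial O\to\R^n$ has a zero.
\item \emph{The deformation lemma.} Let $I$ be a $C^2$ functional on a Hilbert space $E$ which satisfies the Palais--Smale condition and has no critical value in $[\ell,\infty)$. For each $\ell'\in\R$ there is a continuous map $\mathcal D:E\to E$ which fixes $\{I\le\ell\}$ pointwise and sends $\{I\le\ell'\}$ into $\{I\le\ell+1\}$.
\end{itemize}

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{Approximating $F$ by a Newtonian system}

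\begin{definition}
A potential $U\in C^\infty([0,S]\times\R^2)$, where $S>0$, is \emph{admissible} if it vanishes for $\sigma$ near $0$ and near $S$, and if for some $C_0$
\begin{equation}\label{admissible}
|\partial_\sigma^j\nabla^kU(\sigma,x)|\le C_0\jb x^{2-k}\quad(j+k\le2),
\qquad |x\cdot\nabla U-2U|\le C_0\jb x .
\end{equation}
We denote by $\Psi_U:\C^2\to\C^2$ the map from time $0$ to time $S$ of the equation $x''+\nabla U(\sigma,x)=0$.
\end{definition}

\begin{proposition}\label{realize}
There is an admissible $U$ such that $L(\Psi_Uz)-L(z)\ge\frac16\jb z^2$ for all $z\in\C^2$.
\end{proposition}

\begin{proof}
For a map $G:\C^2\to\C^2$ let $\|G\|_*=\sup_z|G(z)|/\jb z$. Let $\G$ be the set of globally Lipschitz maps that are $\|\cdot\|_*$-limits of maps $\Psi_U$. Since $L$ is a quadratic form, by Lemma \ref{mobius} it suffices to show that $F\in\G$.

A Lipschitz map which is a $\|\cdot\|_*$-limit of elements of $\G$ belongs to $\G$. The set $\G$ is also closed under composition. Indeed, admissible potentials can be concatenated, and
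\[
|G_1G_2z-\Psi_1\Psi_2z|\le\operatorname{Lip}(G_1)\,\|G_2-\Psi_2\|_*\jb z+\|G_1-\Psi_1\|_*\jb{\Psi_2z}.
\]

\emph{Step 1: kicks.} Let $g\in C^\infty(\R^2)$ have bounded Hessian and satisfy $|x\cdot\nabla g-2g|\le C\jb x$. We claim that
\[
K_g(x,p)=(x,p-\nabla g(x))
\]
belongs to $\G$. Fix $b\in C_c^\infty(0,1)$ with $b\ge0$ and $\int b=1$. For $S\le1$ take $U=S^{-1}b(\sigma/S)g(x)$. Gronwall's inequality gives $\jb{z(\sigma)}\le C\jb{z(0)}$ on $[0,S]$, with $C$ independent of $S$. Hence $|x(\sigma)-x(0)|\le CS\jb{z(0)}$. Integrating the equation for $p$ gives $\|\Psi_U-K_g\|_*\le CS$, which proves the claim.

The claim applies to polynomials of degree at most two, and to real multiples of $x_1(x_1^2+\delta^2)^{1/2}$ with $\delta>0$. The derivative of the latter function differs from $2|x_1|$ by at most $\delta$. Letting $\delta\to0$, we get $K_g\in\G$ for $g=h\,x_1|x_1|$ and every $h\in\R$.

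\emph{Step 2: affine symplectic maps.} The choice $U=0$, $S=1$ gives the map $T(x,p)=(x+p,p)$. With $K=K_{|x|^2/2}$ we have $KTK=J$, where $J(x,p)=(p,-x)$. So $\G$ contains $J$ and $J^{-1}=J^3$. By Step 1 and conjugation by $J$, it contains all translations and all shears
\[
(x,p)\mapsto(x,p+Bx),\qquad (x,p)\mapsto(x+Bp,p),\qquad B=B^{\mathsf T}.
\]
This family of shears is closed under inversion and generates $\mathrm{Sp}(4,\R)$. Thus $\G$ contains $\mathrm{Sp}(4,\R)$, and in particular $\mathrm U(2)$ and $M$.

\emph{Step 3: functions of one coordinate.} For $a\in S^3\subset\C^2$ let $H_a(z)=(a\cdot z)|a\cdot z|$. Its Hamiltonian vector field is $X_a(z)=-2i|a\cdot z|a$. The function $a\cdot z$ is constant along $X_a$, so the time $h$ flow is $z\mapsto z+hX_a(z)$. For $a=(1,0)$ this is the kick $K_{h\,x_1|x_1|}$. Since $\mathrm U(2)$ acts transitively on $S^3$, all these flows belong to $\G$.

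Let $da$ be the surface measure on $S^3$. The map $z\mapsto\int_{S^3}H_a(z)\,a\,da$ commutes with $\mathrm O(4)$ and is positively homogeneous of degree two. It is therefore equal to $\kappa_0|z|z$ for a constant $\kappa_0$. Taking the inner product with a unit vector $z$ shows that $\kappa_0=\int|a\cdot z|^3\,da>0$. Taking the inner product with $ie$ and then differentiating gives
\begin{equation}\label{average}
H=\frac1{\kappa_0}\int_{S^3}(a\cdot ie)\,H_a\,da,
\qquad
X=\frac1{\kappa_0}\int_{S^3}(a\cdot ie)\,X_a\,da .
\end{equation}

\emph{Step 4: the M\"obius flow.} Fix $\eps\in(0,1)$. By \eqref{average} and homogeneity, there is a Riemann sum $Y=\sum_jb_jX_{a_j}$ with $|Y(z)-X(z)|\le\eps|z|$. Let $G_h\in\G$ be the composition, in any fixed order, of the time $hb_j$ flows of the fields $X_{a_j}$. As $h\to0^+$,
\[
G_hz=z+hY(z)+O(h^2|z|),\qquad \varphi_hz=z+hX(z)+O(h^2|z|).
\]
So $|G_hz-\varphi_hz|\le2\eps h|z|$ for small $h$. If $\Lambda$ is the Lipschitz constant of $X$, then $\varphi_h$ is $e^{\Lambda h}$-Lipschitz and $|G_hz|\le e^{(\Lambda+2)h}|z|$. For $h=t_*/N$ with $N$ large, a telescoping sum gives
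\[
|G_h^Nz-\varphi_{t_*}z|\le2\eps\,t_*\,e^{(\Lambda+2)t_*}|z| .
\]
Hence $\varphi_{t_*}\in\G$. Together with Step 2, this gives $F\in\G$.
\end{proof}

\subsection{A convex and monotone model}

\begin{proposition}\label{model}
There are $W\in C^\infty(\R\times\R^2)$ and constants $A_0,c_1,c,C>0$ such that:
\begin{enumerate}
\item[(W1)] $|\partial_s^j\nabla^kW(s,y)|\le C\jb y^{2-k}$ for $j+k\le2$;
\item[(W2)] $W(s,\cdot)$ is radial for $s\le1$, and $W=A_0\jb y^2$ for $|s|\ge2$;
\item[(W3)] $W\ge c\jb y^2$ and $\nabla^2W\ge c\,\Id$;
\item[(W4)] $|y\cdot\nabla W-2W|\le C\jb y$ and $s\,\partial_sW\ge0$;
\item[(W5)] every solution of $y''+\nabla W(s,y)=0$ satisfies
\[
(y\wedge y')(4)-(y\wedge y')(0)\ge c_1\bigl(1+|y(0)|^2+|y'(0)|^2\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U$ and $S$ be given by Proposition \ref{realize}, and let $\kappa\ge1$ be large. We change variables by
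\[
s=1+\frac{1-e^{-2\kappa\sigma}}{2\kappa},\qquad y=e^{-\kappa\sigma}x .
\]
The interval $0\le\sigma\le S$ corresponds to $1\le s\le s_1$, where $s_1<\frac32$. Choose a smooth, positive, even function $\alpha(s)$ which is nondecreasing on $[0,\infty)$, equals $\frac12\kappa^2e^{4\kappa\sigma}$ on $[1,s_1]$, and equals a constant $A_0$ for $s\ge2$. Set
\[
W(s,y)=\alpha(s)\jb y^2+e^{2\kappa\sigma}U(\sigma,e^{\kappa\sigma}y),
\]
where the second term is extended by zero for $s\notin[1,s_1]$. Then $W$ is smooth and satisfies (W2). Property (W1) and the first half of (W4) follow from \eqref{admissible}.

Property (W3) and the second half of (W4) are clear for $s\notin[1,s_1]$. On $[1,s_1]$ write
\[
W=e^{4\kappa\sigma}\bigl(\tfrac12\kappa^2\jb y^2+\tilde U\bigr),\qquad
\tilde U(\sigma,y)=e^{-2\kappa\sigma}U(\sigma,e^{\kappa\sigma}y).
\]
By \eqref{admissible},
\[
|\tilde U|\le C_0\jb y^2,\qquad|\nabla^2\tilde U|\le C_0,\qquad|\partial_\sigma\tilde U|\le C_0(1+\kappa)\jb y^2 ,
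\]
and $C_0$ does not depend on $\kappa$. For large $\kappa$ this gives (W3), and also
\[
\partial_\sigma W\ge e^{4\kappa\sigma}\bigl(2\kappa^3-C_0(1+5\kappa)\bigr)\jb y^2\ge0 .
\]
We fix such a $\kappa$.

It remains to prove (W5). If $y(s)=e^{-\kappa\sigma}x(\sigma)$, then
\[
y'=e^{\kappa\sigma}(x_\sigma-\kappa x),\qquad
y''+\nabla W(s,y)=e^{3\kappa\sigma}\bigl(x_{\sigma\sigma}+\nabla U(\sigma,x)\bigr),\qquad
y\wedge y'=x\wedge x_\sigma .
\]
By Proposition \ref{realize}, a solution $y$ gains angular momentum at least $\frac16\jb z^2$ on $[1,s_1]$, where $z=(x,x_\sigma)|_{\sigma=0}$. On $[0,1]$ and $[s_1,4]$ the equation is $y''+2\alpha(s)y=0$, so angular momentum is constant there. Finally, $z$ is the image of $(y(0),y'(0))$ under a fixed invertible linear map.
\end{proof}

\subsection{Construction of $V$}\label{construction}

It is convenient to work with period $8$ until \S\ref{conclusion}. Let $\gamma\in(0,1]$, $\mu=2+2\gamma$ and $\nu=\nu(q)=\jb q^\gamma$. Define
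\begin{equation}\label{Vdef}
V(t,q)=\nu^2\,W(\nu t,q),\qquad|t|\le4 .
\end{equation}
By (W2),
\begin{equation}\label{outside}
V(t,q)=A_0\jb q^\mu\qquad\text{if }|t|\ge2\jb q^{-\gamma}.
\end{equation}
In particular this holds for $2\le|t|\le4$, so $V$ extends to a smooth $8$-periodic potential.

\begin{lemma}\label{properties}
If $\gamma$ is small, then $V$ satisfies part 1 of Theorem \ref{main}, and all solutions of \eqref{newton} are defined on $\R$.
\end{lemma}

\begin{proof}
The bounds on $V$ follow from (W1) and (W3). Let $D=2+s\partial_s$. The derivative $\partial_sW$ vanishes for $|s|\ge2$, so (W1) gives
\[
|DW|+|D^2W|\le C\jb y^2,\qquad|\nabla DW|\le C\jb y .
\]
Since $\nabla\log\nu=\gamma q/\jb q^2$, we have
\begin{equation}\label{gradV}
\nabla V=\nu^2\Bigl(\nabla W+\gamma\,DW\,\frac q{\jb q^2}\Bigr),
\end{equation}
where $W$ and its derivatives are evaluated at $(\nu t,q)$. Differentiating again,
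\[
\nu^{-2}\nabla^2V=\nabla^2W+\gamma\,\frac{\nabla DW\otimes q+q\otimes\nabla DW}{\jb q^2}
+\gamma\,DW\,\nabla\frac q{\jb q^2}+\gamma^2D^2W\,\frac{q\otimes q}{\jb q^4}.
\]
The last three terms are $O(\gamma)$, uniformly in $(t,q)$. For small $\gamma$, the Hessian bounds therefore follow from (W1) and (W3).

By (W4) we have $DW\ge2W$. Using \eqref{gradV}, (W4) and (W3), we obtain
\[
q\cdot\nabla V\ge\nu^2\Bigl(2W-C\jb q+2\gamma\frac{|q|^2}{\jb q^2}W\Bigr)\ge\Bigl(\mu-\frac C{\jb q}\Bigr)V .
\]
This proves \eqref{AR} for every $\theta\in(2,\mu)$.

For $|t|\le4$ we have $t\,\partial_tV=\nu^2(s\partial_sW)(\nu t,q)$, and hence
\begin{equation}\label{Vt}
0\le t\,\partial_tV\le CV .
\end{equation}
Along a solution, the energy $\frac12|\dot q|^2+V(t,q)$ has derivative $\partial_tV$. By Gronwall's inequality it cannot blow up at a nonzero time in $[-4,4]$. By the sign in \eqref{Vt}, it does not increase as $t$ approaches $0$ from either side. Since $V$ is coercive and periodic, all solutions are global.
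\end{proof}

\subsection{The gain of angular momentum}

Define the \emph{size} of a solution at time $0$ to be the unique $\rho\ge1$ such that
\begin{equation}\label{size}
\rho^{-2}\jb{q(0)}^2+\rho^{-2-2\gamma}|\dot q(0)|^2=1 .
\end{equation}
Note that $|L(0)|\le\rho^{2+\gamma}$.

\begin{proposition}\label{gainprop}
There is $\gamma_0>0$ such that, for $0<\gamma<\gamma_0$, every solution satisfies
\[
L(-4)=L(0),\qquad L(4)-L(0)\ge\tfrac12c_1\,\rho^{2+\gamma}.
\]
\end{proposition}

\begin{proof}
The first identity holds because $V(t,\cdot)$ is radial for $-4\le t\le0$. In the rest of the proof, constants depend only on $W$, and not on $\gamma$ or on the solution.

\emph{Rescaling.} Put $\eps=1/\rho$, $\Omega=\rho^\gamma\ge1$, and
\[
y(\tau)=\eps\,q(\tau/\Omega),\qquad0\le\tau\le4\Omega .
\]
Then $\eps^2+|y(0)|^2+|y'(0)|^2=1$ and $q\wedge\dot q=\rho^{2+\gamma}\,y\wedge y'$. Set
\[
[y]=(\eps^2+|y|^2)^{1/2},\qquad m=[y]^\gamma,\qquad W_\eps(s,y)=\eps^2W(s,y/\eps).
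\]
By (W1),
\begin{equation}\label{Weps}
|\partial_s^j\nabla^kW_\eps|\le C[y]^{2-k}\quad(j+k\le2),\qquad|DW_\eps|\le C[y]^2 .
\end{equation}
We have $\nu(q)=\Omega m$, so by \eqref{gradV} the equation of motion becomes
\begin{equation}\label{rescaled}
y''=-m^2\nabla W_\eps(m\tau,y)-\gamma m^2\,(DW_\eps)(m\tau,y)\,\frac y{[y]^2}.
\end{equation}

\emph{The interval $0\le\tau\le4$.} Let $Y$ solve $Y''=-\nabla W_\eps(\tau,Y)$ with the same initial data as $y$. Applying (W5) to $Y/\eps$ gives
\[
(Y\wedge Y')(4)-(Y\wedge Y')(0)\ge c_1 .
\]
By \eqref{Weps} and Gronwall's inequality, there is a constant $K\ge2$ such that $[Y]+|Y'|\le K-1$ on $[0,4]$.

Suppose that $[y]\le K$ and $\tau\le4$. Then $m\le K$, and
\[
|m-1|\,[y]\le K\gamma\,[y]\,\bigl|\log[y]\bigr|\le C\gamma .
\]
By \eqref{Weps}, the right side of \eqref{rescaled} then differs from $-\nabla W_\eps(\tau,y)$ by at most
\[
C|m^2-1|\,[y]+C\tau|m-1|\,[y]+C\gamma m^2[y]\le C\gamma .
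\]
Since $\nabla W_\eps$ is $C$-Lipschitz in $y$, Gronwall's inequality gives
\begin{equation}\label{close}
|y-Y|+|y'-Y'|\le C\gamma
\end{equation}
on $[0,4]$, for as long as $[y]\le K$. If $C\gamma\le\frac12$, then \eqref{close} implies $[y]\le K-\frac12$. By continuity, \eqref{close} then holds on all of $[0,4]$. Consequently
\begin{equation}\label{early}
(y\wedge y')(4)-(y\wedge y')(0)\ge c_1-C\gamma .
\end{equation}

\emph{The interval $4\le\tau\le4\Omega$.} Here we need no information about the trajectory. The last term of \eqref{rescaled} is parallel to $y$, so
\[
(y\wedge y')'=-m^2\,y\wedge\nabla W_\eps(m\tau,y).
\]
By (W2), this vanishes unless $m\le2/\tau$. In that case its absolute value is at most
\[
Cm^2[y]^2=Cm^{2+2/\gamma}\le C(2/\tau)^{2+2/\gamma}.
\]
The total change of $y\wedge y'$ on $[4,4\Omega]$ is therefore at most
\begin{equation}\label{late}
C\int_4^\infty(2/\tau)^{2+2/\gamma}\,d\tau\le C\,2^{-2/\gamma}.
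\end{equation}
For small $\gamma$, \eqref{early} and \eqref{late} give $(y\wedge y')(4\Omega)-(y\wedge y')(0)\ge c_1/2$. Multiplying by $\rho^{2+\gamma}$ finishes the proof.
\end{proof}

\subsection{Conclusion of the proof}\label{conclusion}

Decrease $\gamma_0$ so that Lemma \ref{properties} also applies, and let $\mu_0=2+2\gamma_0$. We have $1+|L(0)|\le2\rho^{2+\gamma}$, so Proposition \ref{gainprop} gives
\[
L(4)-L(-4)\ge\tfrac14c_1\bigl(1+|L(-4)|\bigr)
\]
for every solution. By periodicity, the same estimate holds on each interval $[8k-4,8k+4]$.

Now replace $V$ by the $1$-periodic potential $64\,V(8t-4,q)$. Its solutions are the curves $q(8t-4)$, whose angular momentum is multiplied by $8$. This proves part 3 of Theorem \ref{main}. Part 1 is Lemma \ref{properties}, and part 2 is \eqref{outside} with $A=64A_0$. \qed

\section{Proof of Corollary \ref{cor} and Theorem \ref{equilibrium}}\label{consequences}

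\begin{proof}[Proof of Corollary \ref{cor}]
First let $d=2$ and take $V$ from Theorem \ref{main}. By \eqref{gain}, $L(k)\to\pm\infty$ as $k\to\pm\infty$. When $L(k)>0$, \eqref{gain} gives $L(k+1)\ge(1+c)L(k)$. When $L(k+1)<0$, it gives $|L(k)|\ge(1+c)|L(k+1)|$. So $|L(k)|$ grows at least exponentially in both directions.

Let $R_k=\max_{[k,k+1]}\jb q$. On this interval $|\ddot q|\le CR_k^{\mu-1}$, and hence $|\dot q|\le CR_k^{\mu-1}$. It follows that $|L(k)|\le CR_k^\mu$, which proves part 1. The boundary conditions in part 2 force $L(0)=L(1)=0$, contradicting \eqref{gain}.

For $d>2$, write $q=(q',q'')\in\R^2\times\R^{d-2}$ and use the potential
\[
V(t,q')+\jb{q''}^\mu .
\]
It is strictly convex and comparable to $\jb q^\mu$. Each summand $Z$ satisfies $q\cdot\nabla Z\ge\theta Z-C_\theta$ for every $\theta<\mu$. The sum therefore satisfies \eqref{AR}. The component $q'$ solves the planar equation, so both conclusions hold.
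\end{proof}

\begin{proof}[Proof of Theorem \ref{equilibrium}]
We work with the $8$-periodic potential \eqref{Vdef}, for a fixed $\gamma<\gamma_0$; time is rescaled at the end as in \S\ref{conclusion}. Let $\chi:\R^2\to[0,1]$ be smooth and radial, with $\chi=0$ for $|q|\le1$ and $\chi=1$ for $|q|\ge2$. Put $\hat V=\chi V$. This potential satisfies \eqref{AR} and \eqref{Vt}, so its solutions are global. It is radial for $-4\le t\le0$.

We repeat the proof of Proposition \ref{gainprop} for $\hat V$. The difference $\nabla\hat V-\nabla V$ is bounded, so it adds a term of size $O(1/\rho)$ to \eqref{rescaled}. For large $\rho$, this adds $O(1/\rho)$ to the errors in \eqref{close} and \eqref{early}. Estimate \eqref{late} is unchanged, because $q\wedge\nabla\hat V=\chi\,q\wedge\nabla V$. Thus $L(4)-L(0)\ge\frac14c_1\rho^{2+\gamma}$ for large $\rho$. For bounded $\rho$, the difference $L(4)-L(0)$ is bounded by compactness.

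For a solution, let $\rho_k$ be its size at time $8k$, defined as in \eqref{size}. Let $L_k=L(8k)=L(8k-4)$. We have shown that there are constants $c_2,C_2>0$ such that
\begin{equation}\label{almost}
L_{k+1}-L_k\ge c_2\,\rho_k^{2+\gamma}-C_2,\qquad|L_k|\le\rho_k^{2+\gamma}.
\end{equation}
Put $B=(C_2+1)/c_2$. Then $|L_k|\ge B$ implies $L_{k+1}\ge L_k+1$.

If $L_k\ge B$ for some $k$, it follows that $L_j\to+\infty$ as $j\to+\infty$. If $L_k\le-B-C_2$, then $L_{k-1}\le L_k+C_2\le-B$, and so $L_{k-1}\le L_k-1$. By induction, $L_j\to-\infty$ as $j\to-\infty$.

A solution that is bounded on $\R$ has bounded velocity and bounded angular momentum. Hence it satisfies $|L_k|\le B+C_2$ for all $k$. By \eqref{almost}, the sizes $\rho_k$ are then bounded independently of $k$ and of the solution. Periodicity and continuous dependence on initial data give a uniform $C^1$ bound. For the Dirichlet problem on $[-4,4]$ we have $L_0=L_1=0$, so \eqref{almost} bounds $\rho_0$, and we conclude in the same way.
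\end{proof}

\section{The Threshold: Proof of Theorem \ref{threshold}}\label{sharp}

\subsection{The impulse of the example}

We first prove part 2. It suffices to consider the potential \eqref{Vdef}, because rescaling time and adding $\jb{q''}^\mu$ do not affect the claim. Let $P=V-A_0\jb q^\mu$. By \eqref{gradV} and \eqref{outside},
\[
\max_{|q|\le R}|\nabla P(t,q)|\le C\min\bigl\{\jb R,(2/|t|)^{1/\gamma}\bigr\}^{1+2\gamma}.
\]
Split the integral in $t$ at $|t|=2\jb R^{-\gamma}$. Each piece is at most $C\jb R^{1+\gamma}=C\jb R^{\mu/2}$, as required.

\subsection{Estimates for the action}

We now turn to part 1. After subtracting $P(t,0)$, we may assume $P(t,0)=0$. On $E=H^1(\R/\Z;\R^d)$ define
\[
Q(q)=\int_0^1P(t,q)\,dt,\qquad
I_\lambda(q)=\int_0^1\Bigl(\tfrac12|\dot q|^2-V_0(q)\Bigr)dt-\lambda Q(q),\qquad0\le\lambda\le1 .
\]
These functionals are $C^2$, and $I_0$ is even. The critical points of $I_1$ are the $1$-periodic solutions. They satisfy $\int|\dot q|^2=\int q\cdot\nabla V$, so a uniformly bounded family of them has bounded action. It therefore suffices to prove that the critical values of $I_1$ are not bounded above.

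Let $N(q)=1+\int|\dot q|^2+\int|q|^\mu$ and $\beta=\frac12+\frac1\mu$. Define
\[
\omega(b)=1+\sup\bigl\{|Q(q)|:\ I_\lambda'(q)=0\text{ and }|I_\lambda(q)|\le b\text{ for some }\lambda\in[0,1]\bigr\},
\]
where the supremum of the empty set is $0$.

\begin{lemma}\label{action}
\begin{enumerate}
\item For all $\lambda$ and $q$,
\begin{equation}\label{coercive}
\|q\|^2+|Q(q)|\le CN(q)\le C'\bigl(1+|I_\lambda(q)|+\|I_\lambda'(q)\|\,\|q\|\bigr).
\end{equation}
\item If $I_{\lambda_n}(q_n)$ is bounded and $I_{\lambda_n}'(q_n)\to0$, then $(\lambda_n,q_n)$ has a convergent subsequence.
\item On each finite dimensional subspace, $\max_\lambda I_\lambda(q)\to-\infty$ as $\|q\|\to\infty$.
\item $\omega(b)$ is finite, and $\omega(b)=o(b^\beta)$ as $b\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=\|q\|_\infty$. Then
\[
R^{1+\mu/2}\le\min|q|^{1+\mu/2}+\bigl(1+\tfrac\mu2\bigr)\int|q|^{\mu/2}|\dot q|\le CN(q).
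\]
Hence, for every $\eps>0$,
\begin{equation}\label{Qsmall}
|Q(q)|+|Q'(q)q|\le2R\,\pi_P(R)\le\eps N(q)+C_\eps .
\end{equation}
Fix $\theta'\in(2,\theta)$. The hypotheses on $V_0$ give $q\cdot\nabla V_0-\theta'V_0\ge c|q|^\mu-C$. Therefore
\[
\theta'I_0(q)-I_0'(q)q\ge cN(q)-C .
\]
Together with \eqref{Qsmall}, this proves part 1. Part 2 follows, since such a sequence is bounded by part 1 and $\nabla I_\lambda$ is a compact perturbation of the identity. Part 3 follows from \eqref{Qsmall}, the lower bound on $V_0$, and the equivalence of norms in finite dimensions.

For part 4, let $q$ be a critical point of $I_\lambda$ with $|I_\lambda(q)|\le b$. Let $\mathcal E(t)=\frac12|\dot q|^2+V_0(q)$ and $\mathcal E_*=\max\mathcal E$, so that $R\le C\mathcal E_*^{1/\mu}$. Since $\dot{\mathcal E}=-\lambda\nabla P\cdot\dot q$,
\[
\mathcal E_*-\min\mathcal E\le(2\mathcal E_*)^{1/2}\,\pi_P\bigl(C\mathcal E_*^{1/\mu}\bigr)\le\tfrac12\mathcal E_*+C .
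\]
Using \eqref{coercive}, we get $\mathcal E_*\le2\int\mathcal E+C\le CN(q)\le C(1+b)$. Thus $R\le C(1+b)^{1/\mu}$, and $|Q(q)|\le R\,\pi_P(R)=o(b^\beta)$.
\end{proof}

\subsection{The even minimax values}

Choose subspaces $E_1\subset E_2\subset\cdots\subset E$ with $\dim E_k=k$. Let $\Gamma_k$ be the set of odd continuous maps $h:E_k\to E$ that equal the identity outside a bounded set. Define
\[
\ell_k=\inf_{h\in\Gamma_k}\ \sup_{E_k}I_0\circ h .
\]
By Lemma \ref{action}, $\ell_k<\infty$.

\begin{lemma}\label{growth}
For large $k$ we have $\ell_k\ge c\,k^{1/(1-\beta)}$, where $\frac1{1-\beta}=\frac{2\mu}{\mu-2}$.
\end{lemma}

\begin{proof}
Let $n$ be the largest integer with $dn<k$. For $q\in E$, let $0=\tau_0(q)<\dots<\tau_n(q)=1$ divide the integral of $1+|q|^\mu$ into $n$ equal parts. Each $\tau_j$ is even and continuous in $q$.

Let $h\in\Gamma_k$ and $B\ge2n$. The set $O=\{x\in E_k:\int|h(x)|^\mu<B\}$ is a bounded symmetric open neighborhood of $0$. The map $q\mapsto(q(\tau_j(q)))_{0\le j<n}\in\R^{dn}$ is odd and continuous. By the Borsuk--Ulam theorem, there is $q\in h(\partial O)$ that vanishes at all the points $\tau_j(q)$. It satisfies $\int|q|^\mu=B$.

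Let $J_j=[\tau_{j-1},\tau_j]$. We have
\[
\int_{J_j}|q|^\mu\ge\frac Bn-1\ge\frac B{2n},
\qquad\max_{J_j}|q|^2\le|J_j|\int_{J_j}|\dot q|^2 .
\]
Since $\sum|J_j|=1$, these inequalities and convexity give
\[
\int|\dot q|^2\ge\Bigl(\frac B{2n}\Bigr)^{2/\mu}\sum_{j=1}^n|J_j|^{-1-2/\mu}\ge n^2\Bigl(\frac B2\Bigr)^{2/\mu}.
\]
Hence $I_0(q)\ge\frac12n^2(B/2)^{2/\mu}-C(1+B)$. Take $B=\delta n^{2\mu/(\mu-2)}$ with $\delta>0$ small and fixed. Then $B\ge2n$ for large $n$, and the lemma follows.
\end{proof}

\subsection{Conclusion of the proof}

Suppose that the critical values of $I_1$ are bounded above. Put $b=2\ell_k$ and $\omega=\omega(b+1)$. By Lemmas \ref{action} and \ref{growth}, for all large $k$ the number $\ell_k$ exceeds $2\omega+2$ and every critical value of $I_1$. Let $\eta$ be the homeomorphism given by Lemma \ref{path} below for this $b$.

Choose $h\in\Gamma_k$ with $I_0\circ h\le\ell_k+1$. Then
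\[
I_1\circ\eta\circ h\le\ell:=\ell_k+1+\omega .
\]
Fix $f\in E_{k+1}\setminus E_k$, and extend $h$ to the half space $E_k+[0,\infty)f$ by
\[
\hat h(x+tf)=x+tf+\max\{1-t,0\}\,(h(x)-x).
\]
Outside a bounded subset of this half space, $\hat h$ is the identity and $\max_\lambda I_\lambda\le0$. In particular, $I_1\circ\eta\circ\hat h$ is bounded above. The deformation lemma of \S\ref{facts} gives a map $\mathcal D$ which fixes $\{I_1\le\ell\}$ and satisfies $I_1\circ\mathcal D\circ\eta\circ\hat h\le\ell+1$.

The map $g=\eta^{-1}\circ\mathcal D\circ\eta\circ\hat h$ agrees with $h$ on $E_k$ and is the identity outside a bounded set. Its odd extension to $E_{k+1}$ therefore belongs to $\Gamma_{k+1}$. By Lemma \ref{path}, $I_0\circ g\le\ell+1+\omega$. Since $I_0$ is even, we conclude that
\[
\ell_{k+1}\le\ell_k+2+2\,\omega(2\ell_k+1)=\ell_k+o(\ell_k^\beta).
\]
It follows that $\ell_{k+1}^{1-\beta}\le\ell_k^{1-\beta}+o(1)$, and so $\ell_k=o(k^{1/(1-\beta)})$. This contradicts Lemma \ref{growth}. \qed

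\section{Appendix}

\subsection{Deformation along a path of functionals}

We keep the notation of \S\ref{sharp}. The following is a version of Bolle's deformation \cite{Bolle}.

\begin{lemma}\label{path}
Let $b>1$ and $\omega=\omega(b+1)$. There is a homeomorphism $\eta:E\to E$, fixing every $q$ with $\max_\lambda I_\lambda(q)\le0$, such that for $1\le\ell<b-\omega$,
\[
I_0(q)\le\ell\ \Longrightarrow\ I_1(\eta(q))\le\ell+\omega,
\qquad
I_1(\eta(q))\le\ell\ \Longrightarrow\ I_0(q)\le\ell+\omega .
\]
\end{lemma}

\begin{proof}
Let $\chi:\R\to[0,1]$ be Lipschitz, equal to $1$ on $[1,b]$ and to $0$ outside $(0,b+1)$. Let $\psi(x)=x-\max\{-\omega,\min\{x,\omega\}\}$. By the definition of $\omega$, the closed set
\[
\mathcal C=\{(\lambda,q):0\le I_\lambda(q)\le b+1,\ |Q(q)|\ge\omega\}
\]
contains no pair with $I_\lambda'(q)=0$. By part 2 of Lemma \ref{action}, there is $\delta>0$ such that $\|\nabla I_\lambda(q)\|\ge\delta$ on $\mathcal C$. Define
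\[
Z(\lambda,q)=\chi(I_\lambda(q))\,\psi(Q(q))\,\frac{\nabla I_\lambda(q)}{\|\nabla I_\lambda(q)\|^2}
\]
on $\mathcal C$, and $Z=0$ elsewhere. This vector field is locally Lipschitz. By \eqref{coercive} and the lower bound $\delta$, it satisfies $\|Z\|\le C(1+\|q\|)$. Hence $dq/d\lambda=Z(\lambda,q)$ can be solved on $[0,1]$ in both directions. Its map $\eta$ from time $0$ to time $1$ is a homeomorphism, and it fixes every point with $\max_\lambda I_\lambda\le0$.

Along a trajectory,
\[
\frac d{d\lambda}I_\lambda(q(\lambda))=-Q+\chi(I_\lambda)\,\psi(Q).
\]
This has absolute value at most $\omega$ whenever $I_\lambda(q(\lambda))\in[1,b]$. Both implications follow.
\end{proof}

\end{document}
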